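\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Period Integrals in Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for real analytic metrics, topology can replace curvature in estimates for
integrals of Laplace eigenfunctions over submanifolds. On a closed aspherical manifold with
an arbitrary analytic metric, the standard bound can be attained on an analytic submanifold
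only if that submanifold is, up to a double cover, a fiber of a Riemannian submersion onto
a circle. Unless the submanifold is a fiber in some finite cover, the bound improves by a
factor $(\log\log\log\lambda)^{-1/2}$. We also determine exactly which aspherical
manifolds, and which manifolds of dimension at most three, carry an analytic metric with
period integrals of maximal size.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $(M,g)$ be a closed, connected Riemannian manifold of dimension $n\geq 2$, and let
$e_j$ be an orthonormal basis of eigenfunctions, $-\Delta_g e_j=\lambda_j^2e_j$.
Throughout, $\Sigma$ is a closed, connected, embedded submanifold of dimension
$1\leq d\leq n-1$, with codimension $k=n-d$ and induced measure $d\sigma$. After work of
Good \cite{Good} and Hejhal \cite{Hej} on hyperbolic surfaces, Zelditch \cite{Zel} proved
the Kuznecov formula
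\begin{equation}\label{kuznecov}
\sum_{\lambda_j\leq\lambda}\Big|\int_\Sigma e_j\,d\sigma\Big|^2
=c_\Sigma\lambda^k+O(\lambda^{k-1}),\qquad c_\Sigma>0,
\end{equation}
and with it the standard bound
\begin{equation}\label{standard}
\int_\Sigma e_j\,d\sigma=O\big(\lambda_j^{\frac{k-1}{2}}\big).
\end{equation}
We say that $\Sigma$ has \emph{maximal periods} if, for some eigenbasis, the $O$ in
\eqref{standard} cannot be replaced by $o$. This happens for every submanifold of a round
sphere and for rational hyperplanes in a flat torus. The basic problem is to decide when
else it can happen.

The known answers involve curvature or dynamics. Chen and Sogge \cite{CS} excluded maximal
periods for closed geodesics on negatively curved surfaces, and Sogge, Xi and Zhang
\cite{SXZ} gained a factor $(\log\lambda_j)^{-1/2}$ there. Wyman \cite{Wy} obtained the
same gain when $k\geq2$ and the curvature is negative. He also treated hypersurfaces in
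nonpositive curvature, under a rank condition comparing their second fundamental form with
that of horospheres, and he asked to what extent these hypotheses are needed. Canzani and
Galkowski \cite{CG3} proved the logarithmic gain in further cases. These include all curves
in Anosov surfaces, horospheres in Anosov manifolds, and submanifolds with $k>(n+1)/2$ in
manifolds without conjugate points. On an arbitrary manifold, maximal periods require a set
of positive measure of normal geodesics which return normally to $\Sigma$, and indeed recur
\cite{WyLoop,CG1,WX}.

For values at a point there is also an answer which does not mention curvature.

\begin{theorem}[Sogge and Zelditch \cite{SZ}]\label{sz}
If $(M,g)$ is real analytic and $\|e_j\|_\infty$ is not $o(\lambda_j^{(n-1)/2})$, then all
geodesics leaving some point return to it at a common time. In particular $\pi_1(M)$ is
finite.
\end{theorem}

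The flat torus shows that this cannot carry over to submanifolds as it stands. In this
article we find the corresponding obstruction for period integrals and make it
quantitative.

\subsection{Statement of Results}

From now on ``analytic'' means real analytic. Recall that $M$ is \emph{aspherical} if its
universal cover is contractible. Every manifold which admits a metric of nonpositive
curvature, or a metric without conjugate points, is aspherical. The exceptions to our
estimates are the following hypersurfaces.

\begin{definition}\label{fibers}
We call $\Sigma$ a \emph{virtual fiber} if there are a finite cover $M'\to M$ and a smooth
submersion of $M'$ onto a circle, one of whose fibers has image $\Sigma$.

We call $M$ \emph{fibered} if there is a submersion $\theta:M'\to\R/l\Z$ with connected
fibers, where either $M'=M$, or $M'$ is a double cover whose deck involution $\iota$
satisfies $\theta\circ\iota=-\theta$. We call $\Sigma$ a \emph{Riemannian fiber} if it is
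the image of a fiber of such a map $\theta$ with $|d\theta|_g\equiv1$.
\end{definition}

\begin{theorem}\label{main 1}
Let $M$ be aspherical, let $g$ be any analytic metric on $M$, and let $\Sigma$ be an
analytic submanifold.
\begin{enumerate}
\item If $\Sigma$ is not a virtual fiber, and in particular if $k\geq2$, then
\begin{equation}\label{main bound}
\int_\Sigma e_j\,d\sigma
=O\Big(\lambda_j^{\frac{k-1}{2}}\big/\sqrt{\log\log\log\lambda_j}\Big).
\end{equation}
\item If $\Sigma$ has maximal periods, then it is a Riemannian fiber.
\end{enumerate}
\end{theorem}

The metric may have conjugate points and stable closed geodesics, and there is no
condition on the second fundamental form of $\Sigma$. The exception in (2) occurs on every
fibered manifold, and so we obtain a classification.

\begin{theorem}\label{main 2}
Let $M$ be a closed manifold which is aspherical or has dimension at most $3$. The
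following are equivalent.
\begin{enumerate}
\item For some analytic metric on $M$, some analytic submanifold has maximal periods.
\item $M$ is fibered or $\pi_1(M)$ is finite.
\end{enumerate}
\end{theorem}

Both theorems rest on a criterion which is valid on every manifold. Fix $q\in M$ and let
$F$ be the space of paths in $M$ from $\Sigma$ to $q$. This is the homotopy fiber of the
inclusion $\Sigma\to M$, and it does not depend on the metric. Homology has coefficients
in $\Z/2$ unless others are indicated.

\begin{theorem}\label{main 3}
Let $(M,g)$ and $\Sigma$ be analytic.
\begin{enumerate}
\item If $H_i(F)$ is infinite dimensional for some $i$ and $\Sigma$ is not a virtual
fiber, then \eqref{main bound} holds.
\item If $\Sigma$ has maximal periods, then either $\Sigma$ is a Riemannian fiber or
$\sup_i\dim H_i(F)<\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{criteria}
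The bound \eqref{main bound} holds for every analytic metric on $M$ and every analytic
submanifold in each of the following cases.
\begin{enumerate}
\item $M$ is aspherical with nonzero Euler characteristic.
\item $M$ is aspherical and every finite cover has vanishing first Betti number over $\R$.
\item $n\geq3$ and $M=M_1\#M_2$, where $\pi_1(M_1)$ has at least two elements and
$\pi_1(M_2)$ has at least three.
\end{enumerate}
\end{corollary}

Case (1) includes surfaces of higher genus and the manifolds underlying complex hyperbolic
and even dimensional real hyperbolic quotients. Case (2) includes those underlying
irreducible locally symmetric spaces of noncompact type and higher rank.

\begin{remark}\label{quasimodes}
The proof of \eqref{main bound} allows $d\sigma$ to be multiplied by a smooth weight. It
also allows $e_j$ to be replaced by any $L^2$-normalized function with spectrum in
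$[\lambda,\lambda+1/\log\log\log\lambda]$.
\end{remark}

In Section \ref{REDUCTION} we use an estimate of Canzani and Galkowski to reduce the
problem to the measure of the set of normal directions which nearly return. In Section
\ref{RETURNS} we show that if this set is not small, then \emph{all} directions in a
component of the unit normal bundle nearly return at one time. Section \ref{GEOMETRY}
shows that such a time either produces a fibration or forces focal points to accumulate
along every normal geodesic, and that the homology of $F$ forbids the latter. We finish
the proofs in Section \ref{CONCLUSION}.

Counting the indices of returning geodesics is the method of Bott \cite{Bott} and
B\'erard-Bergery \cite{BB}, on which Theorem \ref{sz} relies. See \cite{CFP,Dah} for
related obstructions to positive loops of Legendrian submanifolds. The propagation of
smallness in Section \ref{RETURNS} is of a classical kind; compare \cite{Ves}.

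\subsection{Examples and Limitations of Theorems \ref{main 1} and \ref{main 2}}\mbox{}

\medskip
\noindent\textbf{Fibered Manifolds.} Suppose $\theta:M\to\R/2\pi\Z$ satisfies
$|d\theta|=1$ and $\Delta_g\theta=0$. Then the functions $\cos m\theta$ are eigenfunctions
which are constant on the fibers. Proposition \ref{example} provides such an analytic
metric on every fibered manifold. Thus a closed hyperbolic $3$-manifold carries an
analytic metric with maximal periods if and only if it is fibered.

\medskip
\noindent\textbf{Smooth Metrics.} Analyticity is essential to our method. Inside a
coordinate ball of any manifold, a smooth metric may contain the product of a round $S^k$
and a flat ball $B^d$. A zonal harmonic on $S^k$ with pole $x_0$, multiplied by a cutoff
on $B^d$, satisfies $(\Delta_g+\lambda^2)\Psi=O(1)$. Its integral over
$\{x_0\}\times B^d$ has size $\lambda^{(k-1)/2}$. So the topology of $M$ places no
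restriction on such quasimodes for smooth metrics.

\medskip
\noindent\textbf{The Rate.} Where the hypotheses of \cite{Wy} or \cite{CG3} hold, those
papers give a better rate than \eqref{main bound}. We do not know the best rate in the
generality of Theorem \ref{main 1}. We obtain no power saving, so Reznikov's conjectured
bound $O(\lambda_j^{-1/2+\epsilon})$ on hyperbolic surfaces \cite{Rez} is not addressed.

\section{A Reduction to Returning Directions}\label{REDUCTION}

Let $G^t$ be the geodesic flow on the unit tangent bundle $\pi:SM\to M$, which we equip
with the Sasaki metric. It preserves the canonical contact form $\alpha$, which vanishes
on the unit normal bundle $SN\Sigma$. The manifold $SN\Sigma$ has dimension $n-1$. It is
connected, unless $\Sigma$ is a two-sided hypersurface, in which case it has two
components exchanged by $v\mapsto-v$. For a component $L$ we set
\begin{align*}
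A_L(\epsilon,T)&=\{v\in L:\dist(G^tv,L)\leq\epsilon\text{ for some }t\in[1,T+1]\},\\
\delta_L(t)&=\sup_{v\in L}\dist(G^tv,L),
\end{align*}
and we write $|\cdot|$ for the volume on $L$. The letters $c$ and $C$ denote positive
constants, independent of $\lambda$, $\epsilon$, $t$ and $T$, which may change from line
to line. We will often use that the first two derivatives of $G^t$ are $O(e^{C|t|})$.

We need a special case of the geodesic beam estimate \cite[Theorem 11]{CG2}, in the form
recalled in \cite[Section 1.1]{CG3}. Fix a small $\tau\leq1/4$ and put
$r=8\lambda^{-1/4}$. Take a good cover of $SN\Sigma$ by tubes in the sense of these
papers. All we use is that the tubes have the form
\[
\mathcal T_i=\bigcup_{|s|\leq\tau+r}G^s(D_i),
\]
where $D_i$ lies within distance $r$ of a point $v_i\in SN\Sigma$, and that the centers
$v_i$ form a union of boundedly many $r$-separated sets.

\begin{theorem}[Canzani and Galkowski]\label{beams}
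Let $w\in C^\infty(\Sigma)$, let $\lambda$ be large, and let $2\leq T\leq c\log\lambda$.
Suppose the indices are divided into sets $\mathcal B$, $\mathcal G_1$, $\mathcal G_2$,
and that each $U_m=\bigcup_{i\in\mathcal G_m}\mathcal T_i$ satisfies
$G^tU_m\cap U_m=\emptyset$ for $2\leq t\leq T$. Then every $\Psi$ with
$\|\Psi\|_{L^2}=1$ and spectrum in $[\lambda,\lambda+T^{-1}]$ satisfies
\[
\Big|\int_\Sigma w\Psi\,d\sigma\Big|^2
\leq C\lambda^{k-1}\big(r^{n-1}\#\mathcal B+T^{-1}\big).
\]
\end{theorem}

\begin{proposition}\label{reduction}
If $\lambda$ is large, $2\leq T\leq\log\log\lambda$, and $w$ and $\Psi$ are as above, then
\[
\Big|\int_\Sigma w\Psi\,d\sigma\Big|^2
\leq C\lambda^{k-1}\Big(T^{-1}+\sum_L|A_L(\lambda^{-1/8},T)|\Big).
\]
\end{proposition}

\begin{proof}
Put $i$ in $\mathcal B$ if, for some $t\in[2,T]$, the set $G^t\mathcal T_i$ meets a tube
whose center is in the same component $L$ as $v_i$. Sort the remaining indices into
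$\mathcal G_1$ and $\mathcal G_2$ by component. Then Theorem \ref{beams} applies.

If $i\in\mathcal B$, some point of $D_i$ is carried to within $r$ of $L$ at a time
$t'\in[1,T+1]$. Every $v\in L$ within $r$ of $v_i$ then satisfies
$\dist(G^{t'}v,L)\leq e^{CT}r\leq\lambda^{-1/8}$. So the $r$-ball about $v_i$ in $L$ is
contained in $A_L(\lambda^{-1/8},T)$. These balls have bounded overlap, and hence
$r^{n-1}\#\mathcal B\leq C\sum_L|A_L(\lambda^{-1/8},T)|$.
\end{proof}

To identify the exceptional submanifolds we will need one more result from \cite{CG1}. A
defect measure $\omega$ of a sequence of eigenfunctions is a $G^t$-invariant probability
measure on $SM$. It induces a finite measure on $SN\Sigma$, given for small $\tau$ by
$\omega_\Sigma(B)=(2\tau)^{-1}\omega\big(\bigcup_{|s|\leq\tau}G^sB\big)$.

\begin{theorem}[Canzani and Galkowski]\label{defect}
If a sequence of eigenfunctions has defect measure $\omega$, and $\omega_\Sigma$ is
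singular with respect to volume, then its periods over $\Sigma$ are
$o(\lambda_j^{(k-1)/2})$.
\end{theorem}

\section{Bounds on the Set of Returning Directions}\label{RETURNS}

In this section $(M,g)$ and $\Sigma$ are analytic. Here and below we regard $M$ and $SM$
as smoothly embedded in a Euclidean space in order to compare maps into them. On a ball of
radius $r\leq1$ we have the interpolation inequality
\begin{equation}\label{interpolation}
\|u\|_{C^1}\leq C\|u\|_{C^0}^{1/2}\|u\|_{C^2}^{1/2}+Cr^{-1}\|u\|_{C^0}.
\end{equation}

\begin{proposition}\label{propagation}
There are constants $C_1$ and $T_0$ with the following property. Let $T\geq T_0$, put
$\vartheta=\exp(-e^{C_1T})$, and suppose $\epsilon^\vartheta\leq e^{-T^2}$. If
$|A_L(\epsilon,T)|\geq T^{-1}$, then
\[
\delta_L(t)\leq5\epsilon^\vartheta\qquad\text{for some }t\in[1/2,T+2].
\]
\end{proposition}

\begin{proof}
Choose $0<a<1/8$ so that $(v,s)\mapsto G^sv$ embeds $L\times[-a,a]$ in $SM$, and for
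$b\leq a$ let $\Lambda_b$ be the image of $L\times[-b,b]$. We regard $s$ as a function on
$\Lambda_a$. The restriction of $\alpha$ to $\Lambda_a$ is $ds$. The nearest point
projection $\Pi$ onto $\Lambda_a$ and the function $f_1=\dist(\cdot,\Lambda_a)^2$ are
analytic near $\Lambda_{a/2}$. The function $f_2=\dist(\cdot,L)^2$ is analytic near $L$.

Fix a finite analytic atlas on $L$. The geodesic vector field extends holomorphically to a
complex neighborhood of $SM$. By Gr\"onwall's inequality there are $c_0$ and $C_0$ such
that the following holds with $R=e^{-C_0T}$, for all $v\in L$ and $0\leq t\leq T+2$. If
$G^tv$ is within $c_0$ of $\Lambda_{a/4}$, then $f_1\circ G^t$ extends holomorphically,
with modulus at most $1$, to the complex coordinate ball of radius $2R$ about $v$. If
$G^tv$ is within $c_0$ of $L$, the same is true of $f_2\circ G^t$. Put $r=e^{-T}R$. For
large $T$, Lemma \ref{remez} applies with these radii and with any density
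$\kappa\geq cT^{-2}$.

We first find a ball on which there is a common return time. Each $v\in A_L(\epsilon,T)$
satisfies
\begin{equation}\label{near flowout}
\dist(G^tv,\Lambda_{a/4})\leq C\epsilon
\end{equation}
for some $t\in\frac a4\Z\cap[1-a,T+1+a]$. There are $O(T)$ such times. Cover $L$ by
coordinate balls of radius $r$ with bounded overlap. We find one time $t$ and one ball $B$
such that \eqref{near flowout} holds on a subset of $B$ of density at least $cT^{-2}$.
Lemma \ref{remez}, applied to $f_1\circ G^t$, gives
\[
\|G^t-\Pi G^t\|_{C^0(B)}\leq C\epsilon^{1/2}.
\]
By \eqref{interpolation}, the $C^1(B)$ norm of this difference is at most
$e^{CT}\epsilon^{1/4}$. On $B$ we have $(G^t)^*\alpha=0$ and
$(\Pi G^t)^*\alpha=d(s\circ\Pi G^t)$. Hence $s\circ\Pi G^t$ is within
$e^{CT}\epsilon^{1/4}$ of a constant $s_0\in[-a,a]$ on $B$. The time $t'=t-s_0$ lies in
$[1/2,T+2]$, and
\begin{equation}\label{one ball}
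\dist(G^{t'}v,L)\leq e^{CT}\epsilon^{1/4}\leq\epsilon^{1/5}\qquad\text{for all }v\in B.
\end{equation}

We now spread \eqref{one ball} over $L$. Since $L$ is compact and connected, each of its
points is reached by a chain $B=B_0,B_1,\dots,B_N$ of coordinate balls of radius $r$, with
$N\leq C/r$ and $|B_j\cap B_{j+1}|\geq c|B_{j+1}|$. If
$f_2\circ G^{t'}\leq\epsilon_j\leq c_0^2$ on $B_j$, then Lemma \ref{remez} gives
$f_2\circ G^{t'}\leq\epsilon_{j+1}:=5\epsilon_j^{1/2}$ on $B_{j+1}$. Starting from
$\epsilon_0=\epsilon^{2/5}$, we have $\epsilon_j\leq25\epsilon_0^{2^{-j}}$. Choose $C_1$
so that $2^{-C/r}/5\geq\vartheta$. Then
\[
\epsilon_j\leq25\epsilon^{2\vartheta}\leq25e^{-2T^2}\leq c_0^2\qquad\text{for }j\leq N.
\]
So the induction reaches the end of the chain, and
$\delta_L(t')\leq5\epsilon^\vartheta$.
\end{proof}

\section{Geometry and Topology of Normal Geodesics}\label{GEOMETRY}

In this section $(M,g)$ and $\Sigma$ need only be smooth.

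\subsection{Counting Focal Points}

For $v\in SM$, the symplectic space $\ker\alpha_v$ is identified with the Jacobi fields
perpendicular to the geodesic through $v$. The vertical subspace $\mathcal V$ corresponds
to the fields which vanish at time $0$. Given a Lagrangian subspace
$\ell\subset\ker\alpha_v$, we call a time $s$ \emph{focal} for $\ell$ if
$dG^s\ell\cap\mathcal V\neq0$. If $s_1<s_2$ are not focal, we put
\[
m(\ell;s_1,s_2)=\sum_{s_1<s<s_2}\dim(dG^s\ell\cap\mathcal V).
\]
All crossings with $\mathcal V$ have the same sign, so this finite sum is a Maslov index
\cite{Dui}. In particular it is constant under deformations of $\ell$, and of its base
point, during which $s_1$ and $s_2$ never become focal.

For $v\in SN\Sigma$, let $\ell_v=T_v(SN\Sigma)$. The nonzero focal times of $\ell_v$ are
the focal points of $\Sigma$ along the geodesic through $v$, with their usual
multiplicities. At $s=0$ the intersection has dimension $k-1$. The map
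\[
E:SN\Sigma\times\R\to M,\qquad E(v,s)=\pi(G^sv),
\]
is a local diffeomorphism at $(v,s)$ exactly when $s$ is not focal for $\ell_v$. Fix
$0<a<1/8$ such that no $\ell_v$ has a focal time with $0<|s|\leq a$.

\begin{lemma}\label{almost period}
For each integer $J\geq1$ there is a constant $K$ with the following property. Suppose
$t\geq1/2$ and $\delta_L(t)\leq e^{-Kt}$. Then there is an integer $\mu_L\geq k-1$ such
that
\begin{equation}\label{count}
m(\ell_v;a,a+jt)=j\mu_L\qquad\text{for all }v\in L\text{ and }1\leq j\leq J.
\end{equation}
If $\mu_L=0$, then $\Sigma$ is a virtual fiber. If $\delta_L(t)=0$, then $G^tL=L$ and
\eqref{count} holds for all $j\geq1$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_L(t)$, and allow constants to depend on $J$. We call a quantity
\emph{negligible} if it is at most $e^{Ct}\delta^{1/2}$. By taking $K$ large, we can make
each such quantity smaller than $e^{-C't}$ for any prescribed $C'$.

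Let $\phi:L\to L$ be $G^t$ followed by the nearest point projection onto $L$. For
$1\leq j\leq J$, the maps $G^{jt}|_L$ and $\phi^j$ differ by at most $e^{Ct}\delta$, and
both have $C^2$ norm at most $e^{Ct}$. By \eqref{interpolation},
\begin{equation}\label{C1 close}
\|G^{jt}|_L-\phi^j\|_{C^1}\text{ is negligible.}
\end{equation}
Since $|dG^{jt}\xi|\geq e^{-Ct}|\xi|$, it follows that $|d\phi^j\xi|\geq e^{-Ct}|\xi|$,
and that $dG^{jt}\ell_v$ is at negligible distance from $\ell_{\phi^jv}$ in the bundle of
Lagrangian subspaces.

The bounds on its first two derivatives show that $\phi$ is injective on balls of radius
$e^{-Ct}$. If $\phi v=\phi v'$, then $\dist(G^tv,G^tv')\leq2\delta$, so
$\dist(v,v')\leq e^{Ct}\delta$ and $v=v'$. Thus $\phi$ is an injective local
diffeomorphism of the closed connected manifold $L$, and hence a diffeomorphism.

The times $\pm a$ are not focal for any $\ell$ in a fixed neighborhood of the compact set
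$\{\ell_v:v\in L\}$. Suppose $\ell$ is at negligible distance from some $\ell_{v}$ with
$v\in L$. Then $dG^t\ell$ is at negligible distance from $\ell_{\phi v}$, so none of the
times $\pm a$ and $t\pm a$ is focal for $\ell$. Since $L$ is connected,
$\mu_L=m(\ell_v;a,a+t)$ does not depend on $v$. Joining $dG^{jt}\ell_v$ to
$\ell_{\phi^jv}$ by a shortest path of Lagrangian subspaces, we obtain
\[
m(\ell_v;a+jt,a+(j+1)t)=m(dG^{jt}\ell_v;a,a+t)=m(\ell_{\phi^jv};a,a+t)=\mu_L.
\]
This proves \eqref{count}. If $\delta=0$, then $\phi=G^t|_L$ and the same identities hold
for all $j$. In the same way,
\[
\mu_L\geq m(\ell_v;t-a,t+a)=m(\ell_{\phi v};-a,a)=k-1.
\]

Finally suppose $\mu_L=0$. Then $k=1$, and $E$ is a local diffeomorphism on
$L\times[-a,t+a]$. On $L\times[t-a,t]$, compare $E$ with $E_1(v,s)=E(\phi v,s-t)$. Their
$C^1$ distance is negligible by \eqref{C1 close}, and $\|(dE_1)^{-1}\|\leq e^{Ct}$.
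Interpolate between them in Euclidean space with a fixed cutoff in $s-t$, and project back
to $M$. This gives a local diffeomorphism $L\times[0,t]\to M$ which equals $E$ for
$s\leq t-a$ and $E_1$ for $s\geq t-a/2$. It descends to a local diffeomorphism on the
mapping torus obtained by identifying $(v,t)$ with $(\phi v,0)$. The mapping torus is
closed, so this map is a finite covering of $M$. It takes the fiber $L\times\{0\}$ onto
$\Sigma$.
\end{proof}

We recall the Morse theory of the path space $F$ \cite[Chapter I]{BS}. By Sard's theorem
we may take $q\notin\Sigma$ to be a regular value of $E$. Then $F$ has the homotopy type
of a CW complex with one cell for each solution of
\begin{equation}\label{cells}
E(v,s)=q,\qquad v\in SN\Sigma,\quad s>0.
\end{equation}
The dimension of the cell is the number of focal times of $\ell_v$ in $(0,s)$, counted
with multiplicity. There are finitely many solutions with $s$ in any bounded interval.

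\begin{proposition}\label{no periods}
Suppose $H_i(F)$ is infinite dimensional for some $i$ and $\Sigma$ is not a virtual fiber.
Then there is a constant $K$ such that $\delta_L(t)\geq e^{-Kt}$ for all $t\geq1/2$ and
every component $L$ of $SN\Sigma$.
\end{proposition}

\begin{proof}
Suppose $\delta_L(t)<e^{-Kt}$ with $K$ large. The map $\phi$ above is onto, so
$\dist(G^{-t}v,L)\leq e^{Ct}\delta_L(t)$ for all $v\in L$. Since $G^t(-v)=-G^{-t}v$, we
get $\delta_{-L}(t)\leq e^{Ct}\delta_L(t)$. For $K$ large enough, Lemma
\ref{almost period} with $J=i+1$ therefore applies to every component of $SN\Sigma$.

As $\Sigma$ is not a virtual fiber, $\mu_L$ and $\mu_{-L}$ are positive. So each solution
of \eqref{cells} with $s>a+(i+1)t$ gives a cell of dimension at least $i+1$. Only
finitely many cells have dimension $i$, which contradicts the hypothesis on $H_i(F)$.
\end{proof}

\subsection{The Homology of the Path Space}

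Let $\tilde M$ be the universal cover of $M$. We now give conditions on $M$ alone under
which $F$ has infinite dimensional homology. The duality argument for the first is a
familiar one; compare \cite{Got}.

\begin{proposition}\label{topology}
Suppose one of the following holds.
\begin{enumerate}
\item $M$ is aspherical.
\item $n\geq3$, and the classes of maps $S^{n-1}\to\tilde M$ span an infinite dimensional
subspace of $H_{n-1}(\tilde M)$.
\end{enumerate}
Then, for every $\Sigma$, some $H_i(F)$ is infinite dimensional.
\end{proposition}

\begin{proof}
Suppose every $H_i(F)$ is finite dimensional. The components of $F$ correspond to the
cosets of the image of $\pi_1(\Sigma)$ in $\pi_1(M)$, so this image has finite index.
Replace $M$ by the corresponding finite cover and $\Sigma$ by a lift. This does not change
$\tilde M$, and it replaces $F$ by one of its components. The preimage $\tilde\Sigma$ of
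$\Sigma$ in $\tilde M$ is now connected, and $F$ is also the homotopy fiber of
$\tilde\Sigma\to\tilde M$.

In case (1), $F$ is homotopy equivalent to the manifold $\tilde\Sigma$. Hence $H_*(F)$ is
a finite group, with a top nonzero degree $p$. Take a connected finite cover $M'$ of $M$
whose fundamental group acts trivially on $H_*(F)$, and let $\Sigma'$ be the preimage of
$\Sigma$. In the Serre spectral sequence of $F\to\Sigma'\to M'$, the term
\[
E^2_{n,p}=H_n(M')\otimes H_p(F)
\]
is nonzero, and no nonzero differential enters or leaves it. So $H_{n+p}(\Sigma')\neq0$.
This is impossible since $\dim\Sigma'<n$.

In case (2), $\pi_1(M)$ is infinite. So $\tilde\Sigma$ is a connected noncompact manifold
of dimension at most $n-1$, and $H_{n-1}(\tilde\Sigma)=0$. Replace
$\tilde\Sigma\to\tilde M$ by a fibration $X\to\tilde M$ with fiber $F$ and
$X\simeq\tilde\Sigma$. Then $H_{n-1}(X,F)$ injects into $H_{n-2}(F)$, and so is finite
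dimensional. But the Hurewicz map factors as
\[
\pi_{n-1}(\tilde M)\cong\pi_{n-1}(X,F)\to H_{n-1}(X,F)\to H_{n-1}(\tilde M),
\]
which contradicts (2).
\end{proof}

\begin{lemma}\label{cases}
The connected sums in Corollary \ref{criteria} satisfy hypothesis (2) of Proposition
\ref{topology}. A closed $3$-manifold whose fundamental group is neither finite nor
virtually $\Z$ satisfies (1) or (2).
\end{lemma}

\begin{proof}
For a connected sum, the lifts of the connecting sphere to $\tilde M$ correspond to the
edges of the Bass--Serre tree of $\pi_1(M_1)*\pi_1(M_2)$. Its vertices alternately have
degree at least $2$ and at least $3$, so it contains infinitely many disjoint half-trees.
Hence there are infinitely many lifted spheres which bound pairwise disjoint noncompact
regions. No nonempty finite union of them bounds a compact region, so their classes are
linearly independent.

For the $3$-manifold, $\tilde M$ has one end or infinitely many. By Poincar\'e duality,
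$H_2(\tilde M)\cong H^1_c(\tilde M)$ with coefficients in $\Z$ or $\Z/2$. If there is one
end, then $H_2(\tilde M;\Z)=H_3(\tilde M;\Z)=0$, and $\tilde M$ is contractible. Otherwise
$H_2(\tilde M)$ is infinite dimensional, and all of its classes are spherical by the
Hurewicz theorem.
\end{proof}

\section{The Conclusion of the Proofs of Theorems \ref{main 1}, \ref{main 2} and
\ref{main 3}}\label{CONCLUSION}

\begin{proof}[Proof of Theorem \ref{main 3}(1)]
Let $\lambda$ be large, and take
\[
T=(2C_1)^{-1}\log\log\log\lambda,\qquad\epsilon=\lambda^{-1/8},
\]
where $C_1\geq1$ is as in Proposition \ref{propagation}. Then
$\vartheta=\exp(-\sqrt{\log\log\lambda})\geq(\log\lambda)^{-1/2}$, and so
\[
\epsilon^\vartheta\leq\exp\big(-\tfrac18\sqrt{\log\lambda}\big)\leq e^{-T^2}.
\]
If $|A_L(\epsilon,T)|\geq T^{-1}$ for some $L$, then Proposition \ref{propagation} gives
$t\in[1/2,T+2]$ with $\delta_L(t)\leq5e^{-T^2}$. For large $\lambda$ this contradicts
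Proposition \ref{no periods}. Hence $|A_L(\epsilon,T)|<T^{-1}$ for each $L$. Now
Proposition \ref{reduction} gives \eqref{main bound}, as well as Remark \ref{quasimodes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 3}(2)]
Take a sequence of eigenfunctions with
$|\int_\Sigma e_j\,d\sigma|\geq c\lambda_j^{(k-1)/2}$ which has a defect measure $\omega$.

\emph{An exact period.} Fix a large $T$. By Proposition \ref{reduction}, some component
$L$ satisfies $|A_L(\lambda_j^{-1/8},T)|\geq T^{-1}$ for infinitely many $j$. Proposition
\ref{propagation} gives times $t_j\in[1/2,T+2]$ with $\delta_L(t_j)\to0$. A limit point
$t$ has $\delta_L(t)=0$. By Lemma \ref{almost period}, $G^tL=L$, and by time reversal
$G^t(-L)=-L$. So $G^t$ restricts to a diffeomorphism $\phi$ of $SN\Sigma$ which preserves
each component, and
\begin{equation}\label{periodic}
E(v,s+t)=E(\phi v,s).
\end{equation}

\emph{The case with focal points.} Suppose $\mu_L\geq1$ for every component $L$. By
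\eqref{periodic}, the number $N_L$ of solutions of \eqref{cells} with $v\in L$ and
$jt<s\leq(j+1)t$ does not depend on $j\geq0$. There are no focal times in $(jt,jt+a]$, so
by \eqref{count} the corresponding cells have dimension between $j\mu_L$ and
$(j+1)\mu_L$. Thus there are at most $2\sum_LN_L$ cells of each dimension, and
$\sup_i\dim H_i(F)<\infty$.

\emph{The case without focal points.} Suppose instead that $\mu_L=0$ for some $L$, so that
$k=1$. We show that $\Sigma$ is a Riemannian fiber. By \eqref{periodic}, $E$ induces an
analytic finite covering of $M$ by the mapping torus
\[
M_0=(L\times\R)/\big((v,s+t)\sim(\phi v,s)\big).
\]
Let $\Gamma$ be the deck group of $\tilde M\to M$, and $\Gamma_0$ that of
$\tilde M\to M_0$. We have $\tilde M=\tilde L\times\R$. Let $u:\tilde M\to\R$ be the
second coordinate. It is analytic, its level sets are connected, and $|\nabla u|=1$ by
Gauss' lemma. Following gradient lines, we see that $|u|$ is the distance to $\{u=0\}$.
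The elements of $\Gamma_0$ change $u$ by constants, and these constants form the group
$t\Z$. Since $\Sigma$ is embedded, each set $\{u=jt\}$ with $j\in\Z$ is a connected
component of the preimage of $\Sigma$.

The measure $\omega_\Sigma$ is $\phi$-invariant, and hence so is its absolutely continuous
part. That part is nonzero by Theorem \ref{defect}. Applying $v\mapsto-v$ if necessary, we
obtain a nonzero absolutely continuous $\phi$-invariant measure on $L$. Its product with
$ds$ descends to a finite absolutely continuous measure $\nu$ on $M_0$, invariant under
the flow of $\nabla u$.

Fix $\beta\in\Gamma$ and put $u'=u\circ\beta$. We claim that $u'=\pm u+\text{const}$. The
set $\{u'=0\}$ is a component of the preimage of $\Sigma$. So it either equals one of the
sets $\{u=jt\}$ or lies between two consecutive ones. In both cases $u$ is bounded on it,
which gives $|u|\leq|u'|+C$ on $\tilde M$. By symmetry $|u'|\leq|u|+C$.

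Let $\Gamma_1\subset\Gamma_0$ be a normal subgroup of finite index in $\Gamma$. There are
homomorphisms $\chi,\chi':\Gamma_1\to\R$ with $u\circ\gamma=u+\chi(\gamma)$ and
$u'\circ\gamma=u'+\chi'(\gamma)$. Taking powers of $\gamma$ in the two inequalities above
gives $|\chi(\gamma)|=|\chi'(\gamma)|$. A group is not the union of two proper subgroups,
so $\chi'=\varepsilon\chi$ for a single sign $\varepsilon$. Hence $u-\varepsilon u'$
descends to the closed manifold $\Gamma_1\backslash\tilde M$. Lift $\nu$ to this manifold.
Its invariance gives
\[
0=\int\langle\nabla u,\nabla(u-\varepsilon u')\rangle\,d\nu
=\frac12\int|\nabla u-\varepsilon\nabla u'|^2\,d\nu .
\]
So $\nabla u=\varepsilon\nabla u'$ on a set of positive volume, and by analyticity
everywhere. This proves the claim.

Thus $u$ is equivariant for an isometric action of $\Gamma$ on $\R$, whose image contains
the translations $t\Z$ with finite index. The subgroup $\Gamma^+$ which acts by
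translations has index at most $2$, and its image is $l\Z$ for some $l>0$. So $u$ descends
to a Riemannian submersion $\theta:\Gamma^+\backslash\tilde M\to\R/l\Z$ with connected
fibers, one of which has image $\Sigma$. If $\Gamma^+\neq\Gamma$, we add a constant to
$\theta$ to arrange $\theta\circ\iota=-\theta$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{main 1} and Corollary \ref{criteria}]
Theorem \ref{main 1} follows from Theorem \ref{main 3} and Proposition \ref{topology}. For
the corollary, by Proposition \ref{topology} and Lemma \ref{cases} it remains to exclude
virtual fibers. A closed manifold which submerses onto a circle has zero Euler
characteristic and positive first Betti number, which settles (1) and (2). Its universal
cover is a product with $\R$, and so has at most two ends. In case (3) there are
infinitely many ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 2}]
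Suppose (1) holds and $\pi_1(M)$ is infinite. By Theorem \ref{main 3}(2), either $M$ is
fibered or every $H_i(F)$ is finite dimensional. In the second case $M$ is not aspherical
by Proposition \ref{topology}. So $n=3$, and by Lemma \ref{cases}, $\pi_1(M)$ is virtually
$\Z$. By Perelman's work \cite{MT}, $M$ is covered by $S^2\times S^1$. By \cite{Tol}, $M$
is then an $S^2$-bundle over $S^1$, or $\R P^2\times S^1$, or $\R P^3\#\R P^3$. The last
is the quotient of $S^2\times S^1$ by $(x,\theta)\mapsto(-x,-\theta)$, so all of these are
fibered.

Conversely, if $M$ is fibered then (1) holds by Proposition \ref{example}. If $\pi_1(M)$
is finite, then $n\leq3$ and $M$ has a metric of constant curvature $1$ \cite{MT}. Its
distinct frequencies are at least $1$ apart. For any $\Sigma$, \eqref{kuznecov} shows that
the period functional has norm at least $c\lambda^{(k-1)/2}$ on infinitely many
eigenspaces. Choose an eigenbasis which contains a maximizer in each of them.
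\end{proof}

\section{Appendix}

\subsection{A Propagation of Smallness Lemma}

\begin{lemma}\label{remez}
Let $B\subset\R^m$ be a ball of radius $r$. Let $h$ be holomorphic with $|h|\leq1$ on the
concentric complex ball of radius $R$, and real on $B$. Suppose $|h|\leq\epsilon$ on a
measurable set $A\subset B$ with $|A|\geq\kappa|B|$, where $0<\epsilon\leq1$. If
$r\leq(\kappa/4m)^2R$, then $|h|\leq5\epsilon^{1/2}$ on $B$.
\end{lemma}

\begin{proof}
Put $\varrho=r/R$, and choose $N\geq0$ with $\varrho^{N+1}<\epsilon\leq\varrho^N$. Let $P$
be the Taylor polynomial of $h$ of degree $N$ at the center of $B$. Cauchy's estimates on
complex lines give $|h-P|\leq2\varrho^{N+1}\leq2\epsilon$ on $B$. By the Remez inequality
of Brudnyi and Ganzburg \cite{BG},
\[
\sup_B|P|\leq(4m/\kappa)^N\sup_A|P|\leq\varrho^{-N/2}\cdot3\epsilon\leq3\epsilon^{1/2}.
\qedhere
\]
\end{proof}

\subsection{Maximal Periods on Fibered Manifolds}

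The construction below is an analytic version of Calabi's method for making a closed
$1$-form harmonic \cite{Cal}. We use that a closed manifold has an analytic structure and
an analytic metric, and that analytic functions and vector fields are dense in the smooth
ones \cite{Gra}.

\begin{proposition}\label{example}
A fibered manifold $M$ has an analytic metric for which some analytic hypersurface has
maximal periods.
\end{proposition}

\begin{proof}
Let $\theta:M'\to\R/2\pi\Z$ be as in Definition \ref{fibers}. If $M'=M$, all mention of
$\iota$ below is to be ignored. Approximate $e^{i\theta}$ in $C^1$ by an analytic function
$\zeta$, and replace $\theta$ by the argument of $\zeta+\overline{\zeta\circ\iota}$. We
may thus assume $\theta$ is analytic. Let $g_0$ be the lift to $M'$ of an analytic metric
on $M$, with volume density $\rho_0$, and write $\theta_*\rho_0=b(\theta)\,|d\theta|$.

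Take a smooth vector field $Y_0$ with $d\theta(Y_0)=1/b(\theta)$. For each smooth function
$\psi$ on the circle,
\[
\int_{M'}\psi(\theta)\dv Y_0\,\rho_0=-\int_0^{2\pi}\psi'(\theta)\,d\theta=0.
\]
So $\dv Y_0$ has mean zero on every fiber with respect to $\rho_0/|d\theta|$. The fibers
are connected. By solving a Poisson equation on each of them, we find a smooth field $Z$,
tangent to the fibers, with $\dv Z=\dv Y_0$. Then $Y_0-Z$ is divergence free and
$d\theta(Y_0-Z)>0$.

Approximate $Y_0-Z$ in $C^2$ by an analytic field $Y_1$, and put
$Y_2=Y_1-\nabla\Delta_{g_0}^{-1}\dv Y_1$. This field is divergence free, and it is
analytic by elliptic regularity. If the approximation is close enough, then
$d\theta(Y_2)>0$. Replacing $Y_2$ by $Y_2-\iota_*Y_2$, we may assume that it is odd under
$\iota$. Now set
\[
Y=Y_2/d\theta(Y_2),\qquad\rho=d\theta(Y_2)\,\rho_0.
\]
The flow of $Y$ preserves $\rho$, and $d\theta(Y)=1$.

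Define $g$ by declaring $Y$ to be a unit normal to the fibers, and by taking on the fibers
the conformal multiple of $g_0$ for which the volume density of $g$ is $\rho$. This metric
is analytic and $\iota$-invariant, so it descends to $M$. It satisfies
$\nabla_g\theta=Y$, $|d\theta|_g=1$ and $\Delta_g\theta=0$. Hence the functions
$\cos4m\theta$, $m\geq1$, descend to eigenfunctions on $M$ with frequencies $4m$ and
bounded $L^2$ norms. They all equal $1$ on the image of $\theta^{-1}(\pi/2)$, which is a
connected, embedded, analytic hypersurface.
\end{proof}

\end{document}
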